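\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\Tv}{Tv}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Planar Tverberg Partitions]{Counting Tverberg Partitions in the Plane: Sierksma's Bound up to a Quasi-Polynomial Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sierksma conjectured in 1979 that any $(r-1)(d+1)+1$ points in $\R^d$ have at least $((r-1)!)^d$ Tverberg partitions into $r$ parts. In the plane the conjecture is known only for $r\leq 3$. We prove that any $3r-2$ points in the plane have at least $((r-1)!)^2\exp(-O(\log^7 r))$ Tverberg partitions. This determines the minimal number of such partitions up to a quasi-polynomial factor, with no arithmetic condition on $r$. We also prove the conjectured inequality itself for every set in general position whose half-plane depth exceeds the least possible value $r$ by at least $C\sqrt r\log^{7/2}r$. The proof uses a parity argument to find a point together with weights on the given points, such that three lines through the point divide the weight into six equal parts and the triangles surrounding the point carry a fractional partition. Rounding this fractional partition produces the Tverberg partitions.
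\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Statement of results}
Tverberg's theorem~\cite{Tv66}, whose planar case is due to Birch~\cite{Bi59}, states that any $(r-1)(d+1)+1$ points in $\R^d$ can be divided into $r$ classes whose convex hulls have a common point. Such a division is called a \emph{Tverberg partition}. We write $\Tv(X)$ for the number of unordered Tverberg partitions of a configuration $X$. If $r-1$ points are placed close to each vertex of a simplex and one more point at its center, then $\Tv(X)=((r-1)!)^d$. Sierksma~\cite{Si79} conjectured that this example is extremal, that is,
\begin{equation}\label{eq:sierksma}
    \Tv(X)\geq ((r-1)!)^d \qquad\text{for every } X.
\end{equation}
See~\cite[Section~4.1]{BS18} for the history of the problem.

The cases $r=2$ and $d=1$ are elementary. Hell~\cite{He08b} proved the case $d=2$, $r=3$, and Sober\'on~\cite{So26} recently gave another proof of it. For prime $r$, Vu\v{c}i\'c and \v{Z}ivaljevi\'c~\cite{VZ93} obtained
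\[
    \Tv(X)\geq \frac{1}{(r-1)!}\Bigl(\frac r2\Bigr)^{(r-1)(d+1)/2}.
\]
Bounds of this type were extended to prime powers by Hell~\cite{He07} and to arbitrary $r$ by Blagojevi\'c and Blagojevi\'c~\cite{BB26a,BB26b}. Hell~\cite{He08a} also proved that $\Tv(X)\geq(r-d)!$ for points in general position and $r\geq d$. In the plane, the last bound is roughly the square root of the conjectured value, and the bound for primes is smaller still when $r$ is large.

Our main result closes this gap up to a quasi-polynomial factor. Throughout, $c$, $C$ and the constants implied by $O(\cdot)$ are positive and absolute.

\begin{theorem}[Number of planar Tverberg partitions]\label{thm:main}
For every $r\geq2$ and every configuration $X$ of $3r-2$ points in $\R^2$,
\[
    \Tv(X)\geq ((r-1)!)^2\,\exp\bigl(-C\log^7 r\bigr).
\]
\end{theorem}

The \emph{depth} of a point $z\in\R^2$ is the least number of points of $X$ in a closed half-plane containing $z$. By the centerpoint theorem, some point has depth at least $r$. Deeper points force more partitions.

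\begin{theorem}[Sets with a deep point]\label{thm:deep}
Let $X$ consist of $3r-2$ points in $\R^2$, no three of them collinear. If some point of the plane has depth at least $r+D$, where $D\geq0$, then
\[
    \Tv(X)\geq ((r-1)!)^2\,\exp\Bigl(\frac{cD^2}{r}-C\log^7 r\Bigr).
\]
In particular, Sierksma's inequality~\eqref{eq:sierksma} holds if $D\geq \sqrt{Cr/c}\,\log^{7/2}r$.
\end{theorem}

The last assertion covers, for example, a sample from a Gaussian distribution or from the uniform distribution on a convex body, with probability tending to one as $r\to\infty$. We do not prove the planar conjecture in full. What remains is to remove the factor $\exp(-C\log^7r)$ for sets that are nearly extremal for the centerpoint theorem. We make no claim about $d\geq3$.

\subsection{Outline of the method}
One step of the proof resembles the wall-crossing method of Kabluchko and Tarasov~\cite{KT26}. They show that a count does not change under deformation because the objects that change at a wall come in pairs, and then they evaluate the count in one convenient position. The number $\Tv(X)$ itself is not invariant: for $r=3$ it equals $4$ in Sierksma's example and is divisible by $7$ for the regular heptagon. We apply a parity argument to an auxiliary count. Put $N=3r-2$.

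\smallskip
\emph{Part 1: A point and its weights.}
The theorem of Boros and F\"uredi~\cite{BF84} provides a point $p$ that lies in asymptotically at least $2/9$ of all triangles spanned by $X$. This is the right density for Sierksma's bound. It does not produce partitions, however, because the triangles may use the points of $X$ very unevenly. To correct this, we attach to every $p$ weights $t_1(p),\dots,t_N(p)$ under which all points of $X$ are used equally often. The key step is the following assertion.
\begin{quote}
Although the weights move with $p$, there is a point $p$ at which three concurrent lines divide \emph{its own} weights into six equal parts.
\end{quote}
For the proof we turn a triple of lines and follow the zeros of a planar vector field. They appear and disappear in pairs, and the parity of their number is computed by looking at $X$ from far away.

\smallskip
\emph{Part 2: Counting the partitions.}
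At this point $p$, the weighted density of triangles is $2/9$ plus an explicit nonnegative gain, and the triangles carry a fractional partition of $X$. We cut the plane into $O(\log^2N)$ sectors at $p$, round the fractional partition on the level of sectors, and count the resulting partitions by a product of factorials. The gain pays for the triangles that the sectors do not resolve.

\smallskip
For fixed weights, the division into six parts is Ceder's theorem~\cite{Ce64}, and its use for counting triangles is due to Bukh~\cite{Bu06}. The weights are a hypergraph version of Sinkhorn scaling~\cite{Sk64}. Scaling and entropy were used to count perfect matchings in~\cite{LSW00,CK09}. The step from Tverberg partitions to partitions into triangles around a fixed point follows Hell~\cite{He08a}. The new ingredients are the simultaneous choice of the point and the weights, and a rounding that remains valid when the depth of $p$ is as small as possible.

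\subsection{Organization of the paper}
Section~\ref{sec:BF} contains the parity argument and, as a first application, recovers the Boros--F\"uredi theorem with a remainder term. The weights are constructed in Section~\ref{sec:weights}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:count} and Theorem~\ref{thm:deep} in Section~\ref{sec:deep}. Appendix~\ref{app} records the elementary geometric facts that we need.

\section{The Boros--F\"uredi theorem}\label{sec:BF}

Let $X=(x_1,\dots,x_N)$ and fix $\delta>0$. Let $\nu_i$ be the uniform probability measure on the closed disc of radius $\delta$ around $x_i$. A \emph{weight vector} is a vector $t\in(0,\infty)^N$ with $\sum_i t_i=N$, and we put $\mu_t:=\sum_i t_i\nu_i$. Three points \emph{surround} $p$ if their convex hull contains $p$.

Fix $p$ and $t$, and consider the directed line through $p$ with angle $\varphi\in\R$. Let $I(\varphi)$ be the $\mu_t$-mass on its left minus the mass on its right. Let $M(\varphi)$ be the mass swept by the line as its angle moves from $0$ to $\varphi$, counted with multiplicity and with the sign of $\varphi$. Thus $M$ is continuous and nondecreasing, $M(\varphi+\pi)=M(\varphi)+N$, and $I(\varphi+\pi)=-I(\varphi)$.

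If the forward and backward rays sweep opposite sectors of masses $a$ and $b$, then $M$ increases by $a+b$ and $I$ changes by $2(b-a)$. Hence $I=f\circ M$ for a unique function $f:\R\to\R$, which satisfies
\begin{equation}\label{eq:profile}
    |f(u)-f(u')|\leq 2|u-u'|,\qquad f(u+N)=-f(u).
\end{equation}
We call $f$ the \emph{profile}. Since the measures $\nu_i$ have densities, $I$ and $M$ are jointly continuous in $(p,t,\varphi)$, and therefore $f(u)$ is jointly continuous in $(p,t,u)$.

We call $p$ \emph{balanced} for $t$ if $f$ vanishes on $u_0+\frac N3\Z$ for some $u_0$. In this case three lines through $p$ cut the plane into six sectors of mass $N/6$ each.

\begin{proposition}[Balanced points for moving weights]\label{prop:balanced}
Let $p\mapsto t(p)$ be a continuous map from $\R^2$ to the set of weight vectors. Then some point $p$ is balanced for $t(p)$.
\end{proposition}

\begin{proof}
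Let $f_p$ be the profile of $\mu_{t(p)}$ at $p$. With $u_j:=u+jN/3$, define
\[
    V(p,u):=\sum_{j=0}^2 f_p(u_j)\,e^{\mathrm i\pi u_j/N}\in\mathbb C,
    \qquad
    W(p,u):=\sum_{j=0}^2(-1)^jf_p(u_j)\in\R .
\]
By~\eqref{eq:profile},
\begin{equation}\label{eq:periodic}
    V(p,u+N/3)=V(p,u),\qquad W(p,u+N/3)=-W(p,u).
\end{equation}
The equation $V=0$ means that $f_p(u_0)=-f_p(u_1)=f_p(u_2)$. Hence a common zero of $V$ and $W$ gives a balanced point. Suppose that there is no common zero. Let $\mathbb D$ be a closed disc containing the supports of all $\nu_i$ in its interior.

\medskip
\emph{The view from far away.}
For $p\in\partial\mathbb D$, let $\varphi$ be the angle of the counterclockwise tangent at $p$, and put $u^*(p):=M(\varphi)$. All the mass lies to the left of this tangent, so $f_p(u^*)=N$. Then~\eqref{eq:profile} forces
\[
    f_p(u)=N-2|u-u^*|\qquad\text{for } |u-u^*|\leq N.
\]
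Thus $f_p(u)$ has the same sign as $\cos(\pi(u-u^*)/N)$ for all $u$, and it cannot vanish at all of $u_0,u_1,u_2$. It follows that $V(p,u)e^{-\mathrm i\pi u^*/N}$ has positive real part. When $p$ runs once around $\partial\mathbb D$, the number $u^*$ increases continuously by $2N$. So $V(\cdot,u)$ has no zero on $\partial\mathbb D$, and its winding number along $\partial\mathbb D$ is $1$.

\medskip
\emph{Crossing the walls.}
Replace $V$ by a smooth approximation on $\mathbb D\times\R$ that is still $N/3$-periodic in $u$. If the approximation is close enough, the statement about $\partial\mathbb D$ remains true and $W$ does not vanish on the zero set of $V$. By Sard's theorem, after subtracting a small constant, $0$ is a regular value of $V$ and of $V(\cdot,0)$.

The zero set of $V$ in $\mathbb D\times[0,N/3]$ now consists of finitely many circles and arcs. The arcs end on the two discs $u=0$ and $u=N/3$, and $W$ has constant sign on each arc. In other words, as $u$ increases, zeros of $V(\cdot,u)$ are created and destroyed in pairs on which $W$ has the same sign.

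Let $n_\pm(u)$ be the number of zeros of $V(\cdot,u)$ with $\pm W>0$. Counting the endpoints of the arcs on which $W>0$ shows that $n_+(0)+n_+(N/3)$ is even. By~\eqref{eq:periodic}, $n_+(N/3)=n_-(0)$. Thus $V(\cdot,0)$ has an even number of zeros, all nondegenerate. This contradicts the winding number $1$.
\end{proof}

Let $Q$ be the $\mu_t^{\otimes3}$-measure of the set of ordered triples that surround $p$. For a measure symmetric about $p$, Wendel's formula~\cite{We62} gives $Q=N^3/4$. The next lemma is the well-known correction for asymmetry; compare~\cite{BF84,WW01}.

\begin{lemma}[Triangles around a point]\label{lem:triangles}
We have $Q=\frac14N^3-\frac34\int_0^Nf(u)^2\,du$.
\end{lemma}

\begin{proof}
For $z\neq p$, let $m(z)$ be the mass to the left of the line directed from $p$ to $z$. Almost every triple that does not surround $p$ contains exactly one point having the other two on its left. Hence $N^3-Q=3\int m^2\,d\mu_t$. In almost every pair, exactly one point is on the left of the other, so $\int m\,d\mu_t=N^2/2$. Finally, $|m(z)-N/2|=|I(\varphi)|/2$ for $z$ on the line with angle $\varphi$. Therefore
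\[
    \int m^2\,d\mu_t=\frac{N^3}4+\int\Bigl(m-\frac N2\Bigr)^2d\mu_t=\frac{N^3}4+\frac14\int_0^Nf(u)^2\,du. \qedhere
\]
\end{proof}

Suppose now that $p$ is balanced. Then $|f|\leq\Lambda$, where $\Lambda(u):=2\dist(u,u_0+\frac N3\Z)$, and $\int_0^N\Lambda^2=N^3/27$. Define the \emph{gain}
\[
    g:=\frac1{N^2}\int_0^N(\Lambda^2-f^2)\,du\in\Bigl[0,\frac N{27}\Bigr].
\]
Lemma~\ref{lem:triangles} becomes
\begin{equation}\label{eq:Q}
    Q=\frac29N^3+\frac34\,gN^2 .
\end{equation}
With constant weights, Proposition~\ref{prop:balanced} and~\eqref{eq:Q} give the Boros--F\"uredi theorem for the measure $\sum_i\nu_i$.

\medskip
\emph{What a small gain means.}
The points of $u_0+\frac N6+\frac N3\Z$, where $\Lambda$ is maximal, are called \emph{peaks}. A line through $p$ at which $M$ takes such a value is a \emph{peak line}.

\begin{lemma}[Dissection at a balanced point]\label{lem:dissection}
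Let $p$ be balanced, $N\geq7$ and $0<\eta<1$.
\begin{itemize}
\item[(i)] At every peak, $|f|\geq N/3-14\sqrt{Ng}$.
\item[(ii)] There are $L=O(\eta^{-1}\log N)$ lines through $p$, including a peak line for each of three consecutive peaks, with the following property. If $a_s,b_s$ are the masses of the two opposite sectors in the $s$-th double sector between consecutive lines, then
\[
    \sum_{s=1}^La_sb_s\leq 6\eta Ng+2.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The zeros of $\Lambda$ and the peaks divide $[u_0,u_0+N]$ into six intervals of length $w:=N/6$. Fix one of them and parametrize it by the distance $v\in[0,w]$ from the zero of $\Lambda$. Choose $\eps=\pm1$ with $\eps f\geq0$ at the peak, and put $e(v):=2v-\eps f$. This function is nondecreasing and $4$-Lipschitz, with $e(0)=0$ and $e(w)\leq2w$.

We have $\Lambda^2-f^2=e\cdot(4v-e)\geq0$, and $4v-e\geq w$ for $v\geq 3w/4$. Hence
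\[
    \int_0^we\leq4\int_{3w/4}^we\leq\frac4w\int_0^w(\Lambda^2-f^2).
\]
Summing over the six intervals gives
\begin{equation}\label{eq:e}
    \sum\int_0^we\leq24Ng.
\end{equation}
The Lipschitz bound gives $\int_0^we\geq e(w)^2/8$, so $e(w)\leq14\sqrt{Ng}$. Since $e(w)=N/3-|f|$ at the peak, this is~(i).

For~(ii), cut each of the six intervals at its endpoints and at the distances $1,1+\eta,(1+\eta)^2,\dots$ from its peak. Choose a line for each cut, using the same line for $u_0$ and $u_0+N$. A piece of length $\lambda$ corresponds to a double sector with $a+b=\lambda$, and the increment of $e$ on this piece is $4a$ or $4b$. So $ab$ is at most $\lambda/4$ times this increment. For the piece adjacent to the peak we simply use $ab\leq1/4$. On every other piece, $\lambda\leq\eta(w-v)$ throughout. Thus the interval contributes at most
\[
    \frac14+\frac\eta4\int_0^w(w-v)\,de(v)=\frac14+\frac\eta4\int_0^we,
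\]
and~\eqref{eq:e} completes the proof.
\end{proof}

\section{Self-consistent weights}\label{sec:weights}

Let $q_p(i,j,l)$ be the probability that three independent points with laws $\nu_i,\nu_j,\nu_l$ surround $p$. It is symmetric in the indices and continuous in $p$. Put
\[
    Z_p(t):=\sum_{(i,j,l)\in[N]^3}\bigl(q_p(i,j,l)+N^{-2}\bigr)\,t_it_jt_l .
\]
For a weight vector $t$ we have $Z_p(t)=Q+N$. Consider the measure
\begin{equation}\label{eq:omega}
    \omega(i,j,l):=\frac{N}{3Z_p(t)}\bigl(q_p(i,j,l)+N^{-2}\bigr)\,t_it_jt_l
\end{equation}
on $[N]^3$, whose total mass is $N/3$. The \emph{load} of an index is the total mass of the triples containing it, counted with multiplicity.

\begin{proposition}[A balanced point with uniform loads]\label{prop:weights}
There are a point $p$ and a weight vector $t$ such that $p$ is balanced for $t$, every index has load $1$ under $\omega$, and $t_i\leq9/2$ for all $i$.
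\end{proposition}

\begin{proof}
For fixed $p$, consider the function $y\mapsto\log Z_p(e^{y_1},\dots,e^{y_N})$ on the hyperplane $\sum_iy_i=0$. All coefficients of $Z_p$ lie in $[N^{-2},2]$. Hence the function is strictly convex, it is at least $3\max_iy_i-2\log N$, and its value at $0$ is at most $\log(2N^3)$. So it has a unique minimizer, which depends continuously on $p$.

Let $t(p)$ be the weight vector proportional to $(e^{y_i})_i$ at the minimizer. By the Lagrange condition, $t_i\,\partial_iZ_p/Z_p$ does not depend on $i$. By homogeneity, its value is $3/N$. The load of $i$ is $\frac N3\,t_i\,\partial_iZ_p/Z_p$, so all loads equal $1$. Now choose $p$ by Proposition~\ref{prop:balanced}.

It remains to bound $t_i$. For $z\neq p$, let $\theta(z)$ be the $\mu_t^{\otimes2}$-measure of the ordered pairs that surround $p$ together with $z$. The ray from $p$ opposite to $z$ lies in one of the six closed sectors of mass $N/6$. This sector and its two neighbors form a half-plane. So any two points from the interiors of the two neighbors surround $p$ together with $z$, and $\theta(z)\geq2(N/6)^2$. Since $\partial_iZ_p=3(\int\theta\,d\nu_i+1)$ and $Q\leq N^3/4$, we obtain
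\[
    t_i=\frac{Z_p}{N\bigl(\int\theta\,d\nu_i+1\bigr)}\leq\frac{N^2/4+1}{N^2/18+1}\leq\frac92. \qedhere
\]
\end{proof}

For this $p$ and $t$ we write $Z:=Z_p(t)$ and $\kappa:=2N/Z$. By~\eqref{eq:Q},
\begin{equation}\label{eq:kappa}
    \frac{N^2}9\Bigl(1+\frac{27g}{8N}\Bigr)\leq\frac1\kappa\leq N^2 .
\end{equation}
The part of $\omega$ that comes from the summand $N^{-2}$ in~\eqref{eq:omega} has mass $N^2/(3Z)\leq3/(2N)$.

\section{Counting Tverberg partitions}\label{sec:count}

In this section we prove Theorem~\ref{thm:main}. Since $\Tv(X)\geq1$, we may assume that $r$ is large. By Lemma~\ref{lem:perturb}, we may also assume that $X$ is \emph{generic}: no three of its points are collinear, and no three lines spanned by $X$ meet in a point outside $X$. We often identify an index $i$ with the point $x_i$.

\medskip
\emph{Choice of a Tverberg point.}
Apply Proposition~\ref{prop:weights} for a sequence of radii $\delta\to0$. The resulting points lie within distance $\delta$ of $\Conv X$, because $Q>0$. So we may assume that they converge to some $p_0\in\Conv X$.

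The segments spanned by $X$ subdivide $\Conv X$ into vertices, open edges and open faces. Let $G$ be the member of this subdivision that contains $p_0$, and let $p^*$ be a vertex in the closure of $G$. The convex hull of at most three points of $X$ is a closed union of members of the subdivision. Hence it contains $p^*$ whenever it contains $p_0$.

The vertex $p^*$ is either a point of $X$ or the crossing point of exactly two segments. The \emph{core} $S\subset[N]$ consists of this point, or of the four endpoints of these segments. Put $J:=[N]\setminus S$. Then $|J|=3k$, where $k=r-1$ in the first case and $k=r-2$ in the second.

We also need a set $E$ of \emph{exceptional} indices. If $p_0\in X$, then $E$ consists of this point. Otherwise, $E$ consists of the points of $X$ on spanned lines through $p_0$. In both cases $|E|\leq4$, and the lines joining $p_0$ to the points outside $E$ are pairwise distinct.

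Choose a point $p'$ that lies on no spanned line and belongs to a face whose closure contains $G$. We take $p'$ so close to $p_0$ that the vectors $\pm(x_i-p')$, $i\notin E$, have the same cyclic order as the vectors $\pm(x_i-p_0)$. Finally, fix $\delta$ in our sequence, with its point $p$ and its weights $t$, so small that the following hold.
\begin{itemize}
\item[(a)] $q_p(i,j,l)=0$ whenever $p_0\notin\Conv(x_i,x_j,x_l)$.
\item[(b)] The discs with indices outside $E$ avoid $p$, and no line through $p$ meets two of them. For any points $z_i$ in these discs, the vectors $\pm(z_i-p)$ have the same cyclic order as the vectors $\pm(x_i-p')$.
\end{itemize}

A \emph{Birch partition} of a set is a partition into triples that surround $p'$. A half-plane is \emph{admissible} if it is open and its boundary passes through $p'$ and avoids $X$.

\begin{lemma}[Reduction to Birch partitions]\label{lem:reduction}
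The number $\Tv(X)$ is at least the number of Birch partitions of $J$. Every admissible half-plane contains at least $k$ points of $J$.
\end{lemma}

\begin{proof}
The boundary of a triangle with vertices in $J$ avoids $p^*$ and the face containing $p'$. Since $p^*$ lies in the closure of this face, such a triangle contains $p'$ if and only if it contains $p^*$. So a Birch partition of $J$ becomes a Tverberg partition once we add the core, as one singleton or as two pairs. This proves the first claim.

By~(a), every triple with $q_p>0$ has $p^*$ in its convex hull, and thus has a point in each closed half-plane containing $p^*$. These triples have $\omega$-mass at least $N/3-3/(2N)>r-1$, and all loads are $1$. Hence $p^*$ has depth at least $r$.

Take a line through $p^*$ that avoids $X\setminus\{p^*\}$. Each closed side of it contains exactly $r-k$ points of the core, and hence at least $k$ points of $J$. By genericity, no two points of $J$ are collinear with $p^*$. Lemma~\ref{lem:birch} now divides $J$ into $k$ triangles containing $p^*$. They also contain $p'$, so each has a vertex in every admissible half-plane.
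\end{proof}

\medskip
\emph{The fractional partition.}
Let $\mathcal T$ be the family of three-element subsets of $J\setminus E$ that surround $p'$, and put
\[
    \psi(\Delta):=\kappa\prod_{i\in\Delta}t_i,\qquad\Delta\in\mathcal T .
\]
For a nonnegative function $\chi$ on $\mathcal T$, write $|\chi|$ for its total mass and $\ell_\chi(i):=\sum_{\Delta\ni i}\chi(\Delta)$ for its load at $i\in J$.

By~(a), (b) and Lemma~\ref{lem:alternation}, on triples of indices from $J\setminus E$ the function $q_p$ equals $1$ for the orderings of members of $\mathcal T$ and $0$ otherwise. So $\psi$ arises from $\omega$ by discarding the summand $N^{-2}$ and the triples that meet $S\cup E$, and then forgetting the order. Consequently,
\begin{equation}\label{eq:psi}
    \ell_\psi\leq1,\qquad |\psi|\geq\frac N3-9,\qquad \sum_{i\in J}\bigl(1-\ell_\psi(i)\bigr)\leq27,\qquad \psi\leq\frac{821}{N^2}.
\end{equation}
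The last inequality follows from~\eqref{eq:kappa} and $t_i\leq9/2$.

We shall use most of $\psi$ to form triangles and treat the remaining points by Lemma~\ref{lem:birch}. For this, the remainder must satisfy the depth condition exactly. For $\rho:J\to\R$ and an admissible half-plane $H$, define the \emph{slack}
\[
    s_H(\rho):=\sum_{i\in J\cap H}\rho(i)-\frac13\sum_{i\in J}\rho(i).
\]

\begin{lemma}[Restoring the depth condition]\label{lem:removal}
There is a function $\psi_1$ with $0\leq\psi_1\leq\psi$ and $|\psi|-|\psi_1|=O(\log N)$ such that
\[
    s_H(\one-\ell_\chi)\geq0
\]
for all admissible $H$ and all $\chi$ with $0\leq\chi\leq\psi_1$.
\end{lemma}

\begin{proof}
A member of $\mathcal T$ has one or two vertices in $H$. In the second case we call it \emph{$H$-double}. The slack $s_H(\ell_\chi)$ is exactly the $\chi$-mass of the $H$-double triples. Put $\sigma(H):=s_H(\ell_\psi)$. Lemma~\ref{lem:reduction} gives $s_H(\one)\geq0$, and~\eqref{eq:psi} gives $s_H(\one-\ell_\psi)\geq-9$. Hence
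\begin{equation}\label{eq:slack}
    s_H(\one)\geq\max\{0,\sigma(H)-9\}.
\end{equation}
For $\Delta\in\mathcal T$, let $\sigma^*(\Delta)>0$ be the minimum of $\sigma(H)$ over those $H$ for which $\Delta$ is $H$-double. Define
\[
    \psi_1(\Delta):=\psi(\Delta)\max\bigl\{0,\,1-9/\sigma^*(\Delta)\bigr\}.
\]
Then $s_H(\ell_\chi)\leq\max\{0,\sigma(H)-9\}$ for $0\leq\chi\leq\psi_1$. Together with~\eqref{eq:slack}, this gives the required inequality.

To estimate the discarded mass, we claim that
\begin{equation}\label{eq:level}
    \psi\{\Delta:\sigma^*(\Delta)\leq s\}=O(s)\qquad\text{for } s\geq1 .
\end{equation}
As the boundary of $H$ makes a full turn, the set $J\cap H$ changes $6k$ times, by one point at a time. Divide the turn into $O(1)$ stretches with at most $N/1642$ changes each. Within a stretch, no point changes sides twice.

Consider a stretch that contains a half-plane with $\sigma\leq s$. Let $H$ and $H'$ be the first and the last such half-plane in it, and let $P$ be the set of points that change sides between them. By~\eqref{eq:psi}, the triples containing a given point of $P$ and a second point of $P$ have mass at most $|P|\cdot N\cdot821/N^2\leq1/2$. So the triples with exactly one vertex in $P$ have mass at least
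\[
    \sum_{i\in P}\Bigl(\ell_\psi(i)-\frac12\Bigr)\geq\frac{|P|}2-27 .
\]
Each of these triples is $H$-double or $H'$-double, so their mass is at most $2s$. Thus $|P|\leq4s+54$. A triple that is double for some half-plane between $H$ and $H'$ is $H$-double or meets $P$. Such triples therefore have mass at most $s+|P|=O(s)$. Summing over the stretches proves~\eqref{eq:level}.

Finally, $|\psi|-|\psi_1|=\sum_\Delta\psi(\Delta)\min\{1,9/\sigma^*(\Delta)\}$ and $\sigma^*\leq N$. By~\eqref{eq:level}, the range $\sigma^*\leq9$ and each of the $O(\log N)$ dyadic ranges above it contribute $O(1)$.
\end{proof}

\medskip
\emph{Rounding.}
Apply Lemma~\ref{lem:dissection}(ii) with $\eta:=1/(324\log N)$, so that $L=O(\log^2N)$. An index in $J\setminus E$ is \emph{regular} if its disc meets none of the $L$ lines. By~(b), all but at most $L$ indices in $J\setminus E$ are regular. A \emph{cell} is a nonempty set consisting of all regular indices whose discs lie in one of the $2L$ sectors. For a cell $A$ we put $t(A):=\sum_{i\in A}t_i$.

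Take three cells from three different double sectors. By~(b) and Lemma~\ref{lem:alternation}, either all of their transversals belong to $\mathcal T$ or none does. In the first case we call the triple of cells a \emph{type}, and we identify it with the set of its transversals. There are at most $(2L)^3$ types.

By Lemma~\ref{lem:alternation} again, a member of $\mathcal T$ that has regular vertices and belongs to no type has two vertices in opposite sectors. The $\psi$-mass of such triples is at most
\[
    \kappa N\sum_{s=1}^La_sb_s\leq\frac9N(6\eta Ng+2)\leq54\eta g+1 .
\]
For each type $\tau$ put $n_\tau:=\lfloor\psi_1(\tau)\rfloor$, and define
\[
    n:=\sum_\tau n_\tau,\qquad m_A:=\sum_{\tau\ni A}n_\tau,\qquad \beta:=\frac N3-n .
\]
The quantity $\beta\geq0$ is the total mass that we have given up. It comes from~\eqref{eq:psi}, from Lemma~\ref{lem:removal}, from the indices that are not regular, from the triples that belong to no type, and from the rounding. Hence
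\begin{equation}\label{eq:beta}
    \beta\leq54\eta g+O(\log^6N).
\end{equation}

\begin{proposition}[Product formula]\label{prop:product}
We have
\[
    \Tv(X)\geq\frac{\prod_Am_A!}{\prod_\tau n_\tau!}.
\]
\end{proposition}

\begin{proof}
Obtain $\chi\leq\psi_1$ by scaling $\psi_1$ on each type $\tau$ to total mass $n_\tau$ and setting it to zero elsewhere. Put $\rho:=\one-\ell_\chi$. This function takes values in $[0,1]$ and equals $1$ outside the cells. Its sum over a cell $A$ is the integer $|A|-m_A$, and its total is $3(k-n)$. By Lemma~\ref{lem:removal}, its sum over every admissible half-plane is at least $k-n$.

List $J$ in the angular order around $p'$. By~(b), every cell occupies an arc of this cyclic order that contains no element of another cell. Start the list at the beginning of such an arc, and let $R_0=0,R_1,\dots,R_{3k}$ be the partial sums of $\rho$. Let $Y\subseteq J$ consist of the elements in those positions $j$ for which $\lfloor R_j\rfloor>\lfloor R_{j-1}\rfloor$.

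The set $Y$ contains every element with $\rho=1$. The partial sums are integers at both ends of the arc of each cell. Hence $|A\setminus Y|=m_A$ for all cells $A$, and $|Y|=3(k-n)$. Moreover, since $R_{3k}$ is an integer, the number of elements of $Y$ in any cyclic arc is at least the integer part of the sum of $\rho$ over this arc. So every admissible half-plane contains at least $k-n$ points of $Y$. By Lemma~\ref{lem:birch}, $Y$ has a Birch partition. Fix one.

The set $J\setminus Y$ can be divided into triples, with exactly $n_\tau$ triples of each type $\tau$, in $\prod_Am_A!/\prod_\tau n_\tau!$ ways. Indeed, we may distribute the $m_A$ remaining elements of each cell among labeled triples and then forget the labels within each type. Adding the fixed partition of $Y$ gives distinct Birch partitions of $J$, and Lemma~\ref{lem:reduction} applies.
\end{proof}

\medskip
\emph{The value of the bound.}
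With the convention $0\log0=0$, put
\[
    K:=\sum_A\Bigl(m_A\log\frac{m_A}{t(A)}-m_A+t(A)\Bigr).
\]
Every summand is nonnegative.

\begin{corollary}\label{cor:value}
We have $\log\Tv(X)\geq2\log(r-1)!+\frac g2+K-O(\log^7N)$.
\end{corollary}

\begin{proof}
We use $(j/e)^j\leq j!\leq ej(j/e)^j$ for $j\geq1$, together with $\sum_Am_A=3n$. Proposition~\ref{prop:product} then gives
\[
    \log\Tv(X)\geq\sum_Am_A\log m_A-\sum_\tau n_\tau\log n_\tau-2n-O(L^3\log N).
\]
Since $n_\tau\leq\psi(\tau)=\kappa\prod_{A\in\tau}t(A)$, we have
\[
    \sum_\tau n_\tau\log n_\tau\leq n\log\kappa+\sum_Am_A\log t(A).
\]
Furthermore, $\sum_Am_A\log(m_A/t(A))=K+3n-\sum_At(A)\geq K-3\beta$. Therefore
\[
    \log\Tv(X)\geq\Bigl(\frac N3-\beta\Bigr)\Bigl(\log\frac1\kappa-2\Bigr)+K-3\beta-O(\log^7N).
\]
Now $27g/(8N)\leq1/8$, and $\log(1+x)\geq8x/9$ for $0\leq x\leq1/8$. So~\eqref{eq:kappa} yields
\[
    2\log\frac N3+\frac{3g}N\leq\log\frac1\kappa\leq2\log N,
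\]
and hence
\[
    \log\Tv(X)\geq\frac{2N}3\Bigl(\log\frac N3-1\Bigr)+g+K-3\beta\log N-O(\log^7N).
\]
The first term is at least $2\log(r-1)!-O(\log N)$, because $N/3\geq r-1$. By~\eqref{eq:beta} and the choice of $\eta$, we have $3\beta\log N\leq g/2+O(\log^7N)$.
\end{proof}

Since $g\geq0$ and $K\geq0$, this proves Theorem~\ref{thm:main}.

\section{Sets with a deep point}\label{sec:deep}

We keep the setting of Section~\ref{sec:count} and show that $g+K$ can be small only if $X$ has no deep point.

\begin{proposition}[Gain from depth]\label{prop:depth}
If some point has depth at least $r+D$, then
\[
    D=O\bigl(\sqrt{N(g+K)}+\log^6N\bigr).
\]
\end{proposition}

\begin{proof}
Put $\Theta:=7\sqrt{Ng}+2\sqrt{NK}+3\beta$. By~\eqref{eq:beta} and $g\leq N$, it suffices to show that $D=O(\Theta)$. This is clear if $\Theta\geq N/100$, so assume that $\Theta<N/100$.

Let $H$ be the lighter closed side of one of the three peak lines in the dissection. Lemma~\ref{lem:dissection}(i) gives $\mu_t(H)\leq N/3+7\sqrt{Ng}$. Let $N(H)$ be the number of indices whose discs meet $H$.

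The inequality $a\log(a/b)-a+b\geq(a-b)^2/(2(a+b))$ and the Cauchy--Schwarz inequality give
\[
    \sum_A|m_A-t(A)|\leq2\sqrt{NK}.
\]
The $3n$ indices in $J\setminus Y$ are regular, there are $m_A$ of them in the cell $A$, and only $3\beta$ other indices exist. Since the boundary of $H$ belongs to the dissection, we obtain
\begin{equation}\label{eq:light}
    N(H)\leq\mu_t(H)+2\sqrt{NK}+3\beta\leq\frac N3+\Theta .
\end{equation}

\smallskip
\emph{Case 1: the signs of $f$ at consecutive peaks alternate.}
Direct the three peak lines so that their angles satisfy $\varphi_0<\varphi_1<\varphi_2<\varphi_0+\pi$. Their light sides are right, left, right, or the reverse. These three closed half-planes cover the plane. By~\eqref{eq:light}, every point has depth at most $N/3+\Theta$. Thus $D\leq\Theta$.

\smallskip
\emph{Case 2: $f$ has the same sign at two consecutive peaks.}
By~\eqref{eq:profile}, we may assume that $f$ is positive at the peaks $u$ and $u+N/3$. Let $H$ be the light side of the peak line at $u$, which is its right side. During the following half-turn, the points of $H$ are swept by the backward ray and increase $f$, while the other points decrease $f$.

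By Lemma~\ref{lem:dissection}(i), $f(u+N/3)\geq N/3-N/50$. Also, $f$ vanishes at $u+N/6$, $u+N/2$ and $u+5N/6$. Hence the line sweeps, in this order,
\begin{itemize}
\item mass at least $N/7$ from $H$ during $[u+N/6,\,u+N/3]$;
\item mass at least $N/7$ from outside $H$ during $[u+N/3,\,u+N/2]$;
\item mass $N/6$ from $H$ during $[u+N/2,\,u+5N/6]$.
\end{itemize}
By Lemma~\ref{lem:alternation}, almost every triple with one point from each of these sets surrounds $p$. So the ordered triples that surround $p$ and have two points in $H$ have measure at least $N^3/49$. Every other triple that surrounds $p$ has at least one point in $H$. Summing the loads of the indices counted by $N(H)$, and using $Z=Q+N\leq N^3/3$, we find
\[
    N(H)\geq\frac N{3Z}\Bigl(Q+\frac{N^3}{49}\Bigr)\geq\frac N3-1+\frac N{49}.
\]
For large $N$ this contradicts~\eqref{eq:light}. So Case~2 does not occur.
\end{proof}

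\begin{proof}[Proof of Theorem~\ref{thm:deep}]
Bounded values of $r$ are absorbed by the constant $C$, since $D\leq N$ and $\Tv(X)\geq1$. For large $r$ and generic $X$, Proposition~\ref{prop:depth} gives $g/2+K\geq cD^2/r-O(1)$, and Corollary~\ref{cor:value} proves the claim. By Lemma~\ref{lem:perturb}, passing to a nearby generic configuration does not increase $\Tv(X)$ and lowers $D$ by at most $2$. This affects only the constants.
\end{proof}

\appendix
\section{Convex geometry}\label{app}

The following facts are standard. The second one is due to Birch~\cite{Bi59}.

\begin{lemma}[Alternation]\label{lem:alternation}
Let $z_1,z_2,z_3\neq p$ be points, no two of them collinear with $p$. They surround $p$ if and only if a line making a half-turn about $p$ meets them alternately with its two rays.
\end{lemma}

\begin{proof}
Number the points in the order in which they are met. Let $v_i$ be the forward direction of the line when it meets $z_i$, so that $z_i-p=\alpha_iv_i$ with $\alpha_i\neq0$. The vector $v_2$ is a positive combination of $v_1$ and $v_3$. So the linear dependence among the vectors $z_i-p$, which is unique up to scaling, has coefficients of one sign exactly when the signs of $\alpha_1,\alpha_2,\alpha_3$ alternate.
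\end{proof}

\begin{lemma}[Birch]\label{lem:birch}
Let $Y$ consist of $3j$ points different from $p$, no two of them collinear with $p$. Suppose that every line through $p$ avoiding $Y$ has at least $j$ points of $Y$ on each side. Then $Y$ can be divided into $j$ triples that surround $p$.
\end{lemma}

\begin{proof}
Number the points cyclically by their angle at $p$, and form the triples $\{y_i,y_{i+j},y_{i+2j}\}$. If one of them does not surround $p$, then one of its three angular gaps exceeds $\pi$. This gap contains only $j-1$ points of $Y$, and it contains a half-plane bounded by a line through $p$ that avoids $Y$. This contradicts the assumption.
\end{proof}

\begin{lemma}[Perturbation]\label{lem:perturb}
If $X'$ is sufficiently close to $X$, then $\Tv(X')\leq\Tv(X)$. If, in addition, no three points of $X$ are collinear, then the maximal depth with respect to $X'$ is at least the maximal depth with respect to $X$ minus $2$.
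\end{lemma}

\begin{proof}
There are finitely many partitions, and compact convex hulls with empty intersection keep this property under small perturbations. This proves the first claim.

Let $z$ have depth $h$ with respect to $X$. Every open half-plane whose boundary passes through $z$ contains at least $h-2$ points of $X$. By compactness of the set of directions, there is $\gamma>0$ such that each of these half-planes contains $h-2$ points at distance at least $\gamma$ from its boundary. So $z$ has depth at least $h-2$ after every perturbation of size less than $\gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS18} I.~B\'ar\'any and P.~Sober\'on, Tverberg's theorem is 50 years old: a survey, \emph{Bull. Amer. Math. Soc.} 55 (2018), 459--492.

\bibitem{Bi59} B.~J.~Birch, On $3N$ points in a plane, \emph{Proc. Cambridge Philos. Soc.} 55 (1959), 289--293.

\bibitem{BB26a} M.~Blagojevi\'c and P.~V.~M.~Blagojevi\'c, The number of Tverberg partitions beyond prime powers, arXiv:2610.32086.

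\bibitem{BB26b} M.~Blagojevi\'c and P.~V.~M.~Blagojevi\'c, Tverberg graphs beyond prime powers, arXiv:2611.41670.

\bibitem{BF84} E.~Boros and Z.~F\"uredi, The number of triangles covering the center of an $n$-set, \emph{Geom. Dedicata} 17 (1984), 69--77.

\bibitem{Bu06} B.~Bukh, A point in many triangles, \emph{Electron. J. Combin.} 13 (2006), Note 10.

\bibitem{Ce64} J.~G.~Ceder, Generalized sixpartite problems, \emph{Bol. Soc. Mat. Mexicana (2)} 9 (1964), 28--32.

\bibitem{CK09} B.~Cuckler and J.~Kahn, Hamiltonian cycles in Dirac graphs, \emph{Combinatorica} 29 (2009), 299--326.

\bibitem{He07} S.~Hell, On the number of Tverberg partitions in the prime power case, \emph{European J. Combin.} 28 (2007), 347--355.

\bibitem{He08a} S.~Hell, On the number of Birch partitions, \emph{Discrete Comput. Geom.} 40 (2008), 586--594.

\bibitem{He08b} S.~Hell, Tverberg's theorem with constraints, \emph{J. Combin. Theory Ser. A} 115 (2008), 1402--1416.

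\bibitem{KT26} Z.~Kabluchko and A.~Tarasov, Absorption probabilities for random convex hulls: distribution-freeness via the wall-crossing method, arXiv preprint, August 2026.

\bibitem{LSW00} N.~Linial, A.~Samorodnitsky and A.~Wigderson, A deterministic strongly polynomial algorithm for matrix scaling and approximate permanents, \emph{Combinatorica} 20 (2000), 545--568.

\bibitem{Si79} G.~Sierksma, Convexity without linearity; the Dutch cheese problem, mimeographed notes, University of Groningen, 1979.

\bibitem{Sk64} R.~Sinkhorn, A relationship between arbitrary positive matrices and doubly stochastic matrices, \emph{Ann. Math. Statist.} 35 (1964), 876--879.

\bibitem{So26} P.~Sober\'on, An elementary proof of Sierksma's conjecture for seven points in the plane, arXiv:2604.18485.

\bibitem{Tv66} H.~Tverberg, A generalization of Radon's theorem, \emph{J. London Math. Soc.} 41 (1966), 123--128.

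\bibitem{VZ93} A.~Vu\v{c}i\'c and R.~T.~\v{Z}ivaljevi\'c, Note on a conjecture of Sierksma, \emph{Discrete Comput. Geom.} 9 (1993), 339--349.

\bibitem{WW01} U.~Wagner and E.~Welzl, A continuous analogue of the upper bound theorem, \emph{Discrete Comput. Geom.} 26 (2001), 205--219.

\bibitem{We62} J.~G.~Wendel, A problem in geometric probability, \emph{Math. Scand.} 11 (1962), 109--111.

\end{thebibliography}

\end{document}
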